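\documentclass[lettersize,onecolumn]{IEEEtran}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tree}{\mathrm{tree}}

\title{Fault-tolerant quantum computation with constant time overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a threshold theorem with constant time overhead, in which the time spent on decoding and feed-forward is counted. Below a constant rate of local stochastic noise, every circuit of depth $D$ on $W$ qubits, with arbitrary two-qubit gates, can be simulated to within error $\varepsilon$ in $O(D+\log(WD/\varepsilon))$ time steps. The space overhead is quasi-polylogarithmic. Classical gates are noiseless, but they have fan-in and fan-out two and each takes a time step. Earlier schemes in this setting have a time overhead that grows with the size of the circuit, doubly logarithmically at best. We first reduce universal computation to diagonal gates given by Boolean formulas. We then implement these gates by handing masked data to fast, weakly protected qubits, whose errors can delay the computation but cannot corrupt it.
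\end{abstract}

\section{Introduction}

A quantum algorithm is useful only if its advantage survives the cost of protecting it from noise. The threshold theorem~\cite{AB} shows that this cost is moderate. When physical operations fail with probability below a constant, CSS codes~\cite{CS,Steane} allow one to run a circuit with $N$ locations reliably, with its width and depth multiplied by powers of $\log N$. For classical circuits, von Neumann's construction~\cite{vN} multiplies the depth only by a constant. Aharonov and Ben-Or~\cite{AB} asked whether a constant is also possible for quantum circuits.

Transversal gates are the natural tool, since they take one step whatever the distance of the code. Camps-Moreno, L\'opez, Matthews, Rengaswamy and San-Jos\'e~\cite{source} determine the diagonal transversal gates of a CSS code, and point to universal fault-tolerant computation as a goal of this study. Asymptotically good codes with transversal non-Clifford gates are now available~\cite{SanJose,LWC,LLHL}. However, transversal gates are never universal~\cite{EK}, and the usual remedies, state injection and code switching, must decode a measurement before the computation can continue. The outcome of a logical measurement on a code of distance $d$ depends on at least $d$ bits, so gates of fan-in two need $\log d$ steps to find it. Since $d$ is at least of order $\log N$, each non-Clifford layer waits for a time of order $\log\log N$.

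If classical computation is instantaneous, single-shot error correction gives constant time overhead~\cite{Bombin}. When its time is counted, we know of no threshold theorem that avoids this wait. An overhead of order $\log\log N$ was proposed by Ahn~\cite{Ahn}, and Takada and Yamasaki~\cite{TY} proved a time overhead polynomial in $\log\log N$ with polylogarithmic space overhead. With constant space overhead, logarithmic time overhead is known~\cite{NP,HL}. There are also particular codes, of distance up to $49$, on which each gate of a universal set is one physical layer followed by error correction~\cite{Dua}.

In this paper, we obtain constant time overhead with the classical time counted. Theorem~\ref{thm.main} simulates any circuit of width $W$ and depth $D$, to within error $\varepsilon$, with
\[
\text{depth } O(D+\ell)\quad\text{and}\quad\text{width } W\,2^{(\log \ell)^{O(1)}},\qquad \ell=\log(WD/\varepsilon).
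\]
The ideal gates are arbitrary, and the bound includes their compilation into a finite gate set. As in~\cite{TY,NP,HL}, classical gates are noiseless. We do not settle the version of the question in which they are noisy too.

The proof has two steps. First, we replace $\mu$ layers of a circuit by a constant number of Hadamard layers and of diagonal gates $|x\rangle\mapsto(-1)^{F(x)}|x\rangle$, where the formulas $F$ have depth $O(\mu)$. This is a variant of Speelman's gadgets for circuits of low $T$-depth~\cite{Speelman}. Folkertsma and Speelman~\cite{FS} compress related circuits to constant depth, using unbounded fan-out and additional width. We do not use their result; in our model, a fan-out to $s$ targets costs time $\log s$.

Second, we apply $(-1)^F$ fault-tolerantly in time proportional to the depth of $F$. Boolean functions can be evaluated with few adaptive rounds if garbage may be left behind~\cite{Kang}, so the difficulty is to erase the garbage. Our main new tool, Theorem~\ref{thm.eraser}, does this. We write $F$ as a product in the group $A_5$, following Barrington~\cite{Barrington}, and apply Kilian's randomization~\cite{Kilian} with masks in superposition. The masked garbage is erased by faster, less protected qubits, which use the same method recursively. A test on the masks then either certifies the erasure exactly or allows a repair. This test is akin to a charge measurement in Kitaev's quantum double~\cite{Kitaev} and to the test in quantum private queries~\cite{GLM}. Repairs cause random delays, which we bound along dependency paths, as is usual for asynchronous computation~\cite{BS}.

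Section~\ref{sec:grades} uses standard techniques to build qubits with several grades of protection. Section~\ref{sec:formulas} gives the reduction to diagonal gates, and Section~\ref{sec:erasing} the erasing procedure. We combine them in Section~\ref{sec:universal} and list open problems in Section~\ref{sec:conclusion}.

\medskip

\paragraph*{Notation} Logarithms are in base $2$, and the constants in $O(\cdot)$ are absolute. In a \emph{physical circuit}, at each time step every qubit belongs to one \emph{location}: a preparation of $|0\rangle$, a measurement in the computational basis, or one of the gates $I,X,Z,H,S^{\pm1},T^{\pm1},\mathrm{CNOT}$. A gate may be switched on or off by a classical bit. Bits are processed by noiseless gates of fan-in and fan-out at most two, one layer per time step. There is no geometric constraint. The width counts both qubits and bits.

The noise is \emph{local stochastic} of rate $p$. That is, a random set $\cF$ of locations is drawn, with $\Pr[A\subseteq\cF]\le p^{|A|}$ for every set $A$. The locations in $\cF$ are replaced by arbitrary operations on their qubits and a common environment. These operations may depend on $\cF$ and on earlier outcomes.

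Following the weight enumerators of~\cite{NP}, we define the \emph{weight} of a function $f\geq0$ of $\cF$ as
\[
\|f\|=\inf\Big\{\sum_A c_Ap^{|A|} : c_A\geq0,\ f(\cF)\le\sum_{A\subseteq\cF}c_A\text{ for all }\cF\Big\}.
\]
The weight of an event is that of its indicator. We have $\mathbb{E}f\le\|f\|$ and $\|f+g\|\le\|f\|+\|g\|$. If $f$ and $g$ depend on disjoint sets of locations, then $\|fg\|\le\|f\|\,\|g\|$.

\section{CSS codes with several grades of protection}\label{sec:grades}

We need qubits that trade speed for reliability, together with a safe way of moving data between them.

\begin{definition}
A \emph{graded circuit} is defined like a physical circuit, except that each qubit has a \emph{grade} $L\geq1$. Each operation acts on qubits of a single grade and has a duration that depends on the grade. The only exception is a \emph{link}, which prepares a Bell pair on two qubits of different grades. Classical gates still take one time step. Registers are sent from one grade to another by teleportation through links.
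\end{definition}

The next result combines Knill's error correction by teleportation~\cite{Knill} with the sparse sets of~\cite{AB}.

\begin{proposition}\label{prop.grades}
There is $p_0>0$ such that, for $p\le p_0$, every graded circuit is realized by a physical circuit with the following properties.
\begin{enumerate}
\item An operation of grade $L$, or a link between grades $L'<L$, lasts $O(L^3)$ steps. It has its own $2^{O(L^2)}$ locations and classical gates, which begin at most $O(L^3)$ steps in advance.
\item An operation of grade $L$ has a \emph{failure} event, determined by its own locations, of weight at most $2^{-2^L}$. A link has two such events: a failure of grade $L$, of weight at most $2^{O(L^2)-2^L}$, and a failure of grade $L'$, of weight at most $2^{O(L^2)-2^{L'}}$.
\item The physical circuit acts as the graded circuit, with each failed operation replaced by some operation on its qubits and the environment. A link with only a failure of grade $L'$ acts as an ideal link followed by some operation on its qubit of grade $L'$ and the environment.
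\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the $[[49,1,9]]$ CSS code obtained by concatenating the Steane code with itself. A qubit of grade $L$ is a block of the $L$-fold concatenation of $Q$, on which Clifford gates are transversal. Operations of grade $0$ are physical locations.

Call $|0\rangle$, $T|+\rangle$ and the Bell pair the \emph{resources}. For each one, fix a physical circuit that prepares it in $Q$ in such a way that one faulty location leaves an error on at most one qubit per block. For instance, run an encoder for the outer Steane code using the fault-tolerant gadgets of~\cite{AGP} for the inner one, and end with error correction. Append a layer of identity gates.

For $L=0$, a set of positions is \emph{$k$-sparse} if it is empty. For $L\geq1$, it is $k$-sparse if its restriction to all but at most $k$ of the $49$ sub-blocks is $k$-sparse. By induction, a union of $k$ sets that are $1$-sparse is $k$-sparse. Decoding a transversal measurement level by level corrects any $4$-sparse error and has classical depth $O(L)$. Call a block \emph{clean} if it is a code state up to a Pauli \emph{frame}, computed from the outcomes, and a linear combination of Pauli errors with $1$-sparse supports.

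\emph{Construction.} A resource of grade $L$ is made by running the fixed circuit with operations of grade $L-1$, timed to end when the resource is needed. An operation of grade $L$ is a sequence of \emph{cycles}, each of constant duration. A cycle takes in a resource, or measures a block transversally, or applies a transversal Clifford gate and teleports each block involved through a new Bell pair. The output half of that pair passes directly to the next cycle, which owns its later locations.

Pauli corrections are recorded in the frame instead of being applied. The outcomes of a cycle are adjusted by the frames of the resources and decoded in a pipeline, and the logical frame is updated with $O(1)$ gates per cycle. The delay after which frames and outcomes are known thus grows by $O(L)$ from grade $L-1$ to grade $L$, so it is $O(L^2)$. A switching bit is broadcast over a block in time $O(L)$. A $T$ gate is performed by injection, followed by a switched $S$ gate. All waiting is done with identity cycles, and every operation begins with an identity cycle on each input block. Hence an operation has $O(L^2)$ cycles, and item 1 for operations follows by induction.

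\emph{Failures.} An operation of grade $L$ fails if the positions of the faults in one of its cycles are not $1$-sparse, or if two operations of grade $L-1$ fail in the preparation of one of its resources. Let $f_L$ bound the weight of the first event for one cycle, and let $q_L$ bound the weight of failure. Then $f_0,q_0=O(p)$ and
\[
f_L\le\tbinom{49}{2}f_{L-1}^2,\qquad q_L\le O(L^2)\,(f_L+q_{L-1}^2).
\]
Since $\sum_L2^{-L}\log L$ converges, we get $q_L\le2^{-2^L}$ for small $p$.

We prove item 3 by induction, together with the claim that an operation which does not fail has clean outputs. Consider a resource used by such an operation. At most one operation fails in its preparation. If that operation is in the last layer, only one sub-block is not clean. Otherwise, all sub-blocks are clean and at most one per block carries a logical error. In both cases, the resource is correct and clean.

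In a cycle with clean inputs, the measured bits receive errors from at most two input blocks, one half of a Bell pair, and the faults of the cycle. Expanding in Pauli operators, each term is $4$-sparse and is decoded correctly. Thus the cycle acts ideally. Its outputs are halves of resources, so they are clean. If an input block comes from a failed operation, the initial identity cycle still outputs a clean block, and we regard its logical effect as part of that failed operation. This completes the induction.

\emph{Links.} Prepare a Bell pair of grade $L$ and let its first half wait. A failure of grade $L$ is a failure in these two tasks. The second half consists of $49$ qubits of grade $L-1$. Apply the inverse encoder of $Q$ to them, and repeat down to grade $L'$. The inverse encoder is a Clifford circuit, so the frames can be collected at the end. This takes time $O(L^3)$. A failure of grade $L'$ is the failure of any of the $2^{O(L^2)}$ operations of grade at least $L'$ inside the link, including those that prepare resources. If there is none, the decoding is exact. In any case, it does not touch the first half.
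\end{proof}

Our procedures have random running times, so each part must start when its inputs are ready.

\begin{definition}
A \emph{routine} is a graded circuit that is run at most once, when triggered by classical signals, and that emits a signal when it ends. Its size is the number of its operations and classical gates, including identities. A \emph{program} is a set of routines in which each register is used by $O(1)$ routines, and routines that may overlap in time share only registers that they use as controls.
\end{definition}

\begin{lemma}\label{lem.program}
A program can be realized by a fixed graded circuit. A routine of size $s$, with $d$ quantum layers, classical depth $d'$ and grades at most $L$, takes time $O(\log s+d'+dL^3)$ and physical width $s\,2^{O(L^2)}$.
\end{lemma}

\begin{proof}
Give each routine its own qubits, and move its data to new qubits after each layer. It accesses a shared register through a CNOT copy, made at the start and undone at the end. Preparations, measurements and links are repeated periodically on scratch qubits, which are connected to the data by switched swaps. A routine uses only those that begin after its trigger. Now each qubit meets $O(1)$ gates. Color the gates of each grade with $O(1)$ colors so that gates sharing a qubit have different colors, and cycle through the colors, with each gate switched off until it is needed. The trigger is broadcast in time $O(\log s)$ and is then passed from layer to layer.
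\end{proof}

\begin{example}\label{ex.fanout}
We will often use fan-out by measurement~\cite{BKP}. To copy a qubit $z_0$ in the computational basis, prepare $z_1,\dots,z_s$ in $|+\rangle$, measure all the parities $z_{i-1}+z_i$, and flip $z_i$ according to the sum of the first $i$ outcomes. To undo the copies, measure them in the $X$ basis and apply $Z$ to $z_0$ according to the sum of the outcomes. Both routines have $O(1)$ quantum layers and take time $O(\log s+L^3)$.
\end{example}

\section{Diagonal gates given by formulas}\label{sec:formulas}

There is no noise in this section, and arithmetic on bits is over $\F_2$. A \emph{formula gate} is a diagonal gate $|x\rangle\mapsto(-1)^{F(x)}|x\rangle$, where $F$ is a Boolean formula with gates of fan-in two. We will keep track of Pauli corrections with the following class of functions.

\begin{definition}
Consider directed acyclic graphs whose edges are labeled by $1$ or by a variable. The empty graph has \emph{height} $0$. A graph has height at most $h+1$ if it is the disjoint union of two graphs of height at most $h$, or if deleting one vertex leaves a graph of height at most $h$. If $A$ is the labeled adjacency matrix, let $P=(I+A)^{-1}=\sum_jA^j$. A \emph{path sum} is an entry $P_{st}$, given together with its graph.
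\end{definition}

\begin{lemma}\label{lem.paths}
Take a graph of height $h$, and let $\alpha,\beta$ be vectors of constants and variables indexed by its vertices.
\begin{enumerate}
\item The graph has at most $2^h$ vertices, and $\beta^TP\alpha$ has a formula of depth at most $3h$.
\item The functions $e_s^TP\alpha$ and $\beta^TPe_t$ are path sums, and so are the sum and the product of two path sums. In each case, the new graph contains one copy of each old graph, and the height grows by at most $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of vertices is clear. The form $B(\beta,\alpha)=\beta^TP\alpha$ is additive under disjoint unions. Let $B'$ be the form of the graph with a vertex $w$ deleted. Since a path visits $w$ at most once,
\[
B(\beta,\alpha)=B'(\beta,\alpha)+\big(\beta_w+B'(\beta,A_{\bullet w})\big)\big(\alpha_w+B'(A_{w\bullet},\alpha)\big).
\]
The column $A_{\bullet w}$ and the row $A_{w\bullet}$ are again vectors of constants and variables, so item 1 follows by induction.

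For item 2, add a sink with incoming labels $\alpha$, or a source with outgoing labels $\beta$. For a sum, take the disjoint union and add a common source and a common sink. For the product $P_{st}P'_{s't'}$, take the disjoint union and add a vertex $w$ with edges $t\to w\to s'$.
\end{proof}

\begin{theorem}\label{thm.formulas}
Let $U$ be a circuit of depth $\mu$ on $W$ qubits, made of $H$ and $CCZ$ gates. Then $U$ can be implemented exactly on $W2^{O(\mu)}$ qubits in $O(1)$ stages, with ancillas that start in $|0\rangle$ and are discarded. Each stage is either a layer of Hadamard gates, or a product of formula gates of depth $O(\mu)$ in which every qubit occurs in $2^{O(\mu)}$ formulas.
\end{theorem}

\begin{proof}
We first describe an adaptive procedure. After each layer, the state equals the ideal one up to a global phase and an operator $X^{f}Z^{g}$ on each wire. Here $f$ and $g$ are path sums in the earlier outcomes, and they are initially zero. New qubits start in $|+\rangle$, and all measurements are in the $X$ basis.

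To apply $H$ to a qubit $x$, take a new qubit $y$, apply $(-1)^{xy}$, and measure $x$, with outcome $a$. The wire continues on $y$, and $(f,g)$ becomes $(g+a,f)$.

To apply $CCZ$ to $x_1,x_2,x_3$, we need the phase $(-1)^{(x_1+f_1)(x_2+f_2)(x_3+f_3)}$. We apply the cubic term $x_1x_2x_3$ directly. A linear term such as $f_2f_3x_1$ is accounted for by adding $f_2f_3$ to $g_1$. For a quadratic term such as $f_1x_2x_3$, write $f_1=P_{st}$, with adjacency matrix $A$. Take two vectors $u,v$ of new qubits indexed by the vertices, and apply the phase with exponent
\begin{equation}\label{eq.gadget}
u^T(I+A)v+x_2v_s+x_3u_t.
\end{equation}
Measure $u$ and $v$, with outcomes $\alpha$ and $\beta$. The sum over $u$ forces $v=P(x_3e_t+\alpha)$. Thus, up to a scalar, we have applied the phase with exponent
\[
(x_2e_s+\beta)^TP(x_3e_t+\alpha)=f_1x_2x_3+(e_s^TP\alpha)x_2+(\beta^TPe_t)x_3+\beta^TP\alpha.
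\]
We add the two linear coefficients to $g_2$ and $g_3$.

By Lemma~\ref{lem.paths}, each layer increases the heights by $O(1)$, makes $O(1)$ copies of each graph, and uses each new outcome $O(1)$ times. So all heights are $O(\mu)$. Moreover, an outcome of layer $l$ labels $2^{O(l'-l)}$ edges in the gadgets~\eqref{eq.gadget} of layer $l'>l$.

We now remove the adaptivity. Let $z$ be the vector of all the qubits, and let $a_i$ be the outcome of the measured qubit $z_i$. The exponent~\eqref{eq.gadget} is affine in the outcomes, so the total exponent has the form $\phi_0(z)+\sum_ia_i\phi_i(z)$. Here $\phi_0$ is a sum of monomials of degree at most three. Each $\phi_i$ is a sum of quadratic monomials, one for each edge labeled $a_i$, in qubits measured in later layers than $z_i$. Up to normalization, the Kraus operator of the outcome $a$ is
\[
\psi\mapsto\sum_z\psi(z_{\mathrm{in}})\,(-1)^{\phi_0(z)+\sum_ia_i(z_i+\phi_i(z))}\,|z_{\mathrm{out}}\rangle.
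\]
Let $\Phi$ replace each measured coordinate $z_i$ by $z_i+\phi_i(z)$ and fix the outputs. This map is triangular, hence a bijection. We obtain the same Kraus operators by applying $(-1)^{\phi_0}$, then $\Phi$, and then all the measurements at once.

The coordinates of $\Phi$ have formulas of depth $O(\mu)$. Let $\delta_l$ be the depth needed for a coordinate of $\Phi^{-1}$ measured in layer $l$. If $z'=\Phi(z)$, then $z_i=z'_i+\phi_i(z)$. Group the monomials of $\phi_i$ by their layer $l'$, add each group by a balanced tree, and place that tree at depth $O(l'-l)$. This gives $\delta_l\le\max_{l'>l}(\delta_{l'}+O(l'-l))$, so $\delta_l=O(\mu)$.

Adding a formula $F$ to a qubit $b$ is the formula gate $(-1)^{bF}$ between two Hadamard gates on $b$. We apply $\Phi$ by writing $\Phi(z)$ into a new register and then adding $\Phi^{-1}$ of that register to the old one. Finally, we replace the measurements by Hadamard gates and apply the corrections $X^fZ^g$ coherently. Their formulas have depth $O(\mu)$ by Lemma~\ref{lem.paths}. Altogether, there are $O(1)$ stages.

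Each gate of $U$, counting identities, accounts for $2^{O(\mu)}$ qubits and formulas, where each monomial of $\phi_0$ is a separate formula. A formula involves only gates within distance $O(\mu)$ of its own in the graph of $U$, which has bounded degree. This gives the remaining bounds.
\end{proof}

\section{Erasing products with unreliable helpers}\label{sec:erasing}

Let $G=A_5$. We identify $G$ with $60$ of the $64$ words of $\F_2^6$, call the other four words \emph{junk}, and let multiplication by a group element fix the junk words. Each node $u$ of the complete binary tree of height $M$ corresponds to an interval $(a,b]$ of leaves. For $g\in G^{2^M}$, let
\[
g_u=g_{a+1}\cdots g_b,\qquad |\tree(g)\rangle=\bigotimes_u|g_u\rangle.
\]
We want to apply $|\tree(g)\rangle\mapsto|g\rangle$ coherently. Clearing the nodes from the root down at grade $L$ takes time $O(ML^3)$. Our aim is time $O(M)$ with the same reliability.

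\begin{definition}
Fix a sufficiently large constant $M_0$ of the form $2^{2^j}$. A pair $(M,L)$ is \emph{admissible} if $M\geq M_0$ has this form and $2\log M\le L\le M^{1/20}$. An \emph{$(M,L)$-eraser} is a program with a register of grade $L$ for each node. It is started by a signal at some time $t$, and does not use these registers earlier. It \emph{releases} each leaf $i$ by a signal at some time $t+T_i$, and does not use that leaf afterwards.
\end{definition}

The uniform superposition over $G$ is not available exactly, so we use the following substitute. A \emph{mask} is a register $\rho$ of $2^L$ words, at grade $L$. The group $G$ acts on it by left multiplication on every word. Let $\Omega$ be the set of values with at least one word in $G$, and let $\pi(\rho)$ be the first such word. Then $\pi(y\rho)=y\pi(\rho)$ on $\Omega$. Outside $\Omega$, we set $\pi=1$. Write $|\Omega\rangle$ for the uniform superposition over $\Omega$, and $|\mathbf{+}\rangle$ for that over all values. Both states are invariant under $G$.

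We \emph{prepare} a mask in $|\Omega\rangle$ by measuring membership in $\Omega$ on $|\mathbf{+}\rangle$. We \emph{test} a mask by measuring the projector onto $|\mathbf{+}\rangle$. These measurements, and the computation of $\pi$, take $O(L)$ layers.

The preparation has the unwanted outcome with probability $\eta=16^{-2^L}$, and so does the test of a mask in the state $|\Omega\rangle$. In both cases the measured state is a fixed pure state. We may therefore attach to each such measurement an independent coin of bias $\eta$, and let the coin decide the outcome whenever the measurement is ideal and the register is in that state. This does not change the distribution of the run. We treat the coins as additional locations, which contribute $\eta$ instead of $p$ to weights. A coin showing the unwanted outcome counts as a failure of grade $L$.

We now construct the eraser. For $M=M_0$, it clears the nodes from the root down. For $M>M_0$, let $m=\sqrt M$ and $L'=2\log m<L$, so that $(m,L')$ is admissible. Cut the tree into $m$ generations of subtrees of height $m$, called \emph{pieces}. The leaves of a piece are the roots of its child pieces. Each piece has its own $(m,L')$-eraser, called its \emph{helper}.

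Let $B$ be a piece with leaves $w_1,\dots,w_{2^m}$, and let $y_a=g_{w_1}\cdots g_{w_a}$. The piece has its own masks $\rho_0,\dots,\rho_{2^m}$, and we write $r_a=\pi(\rho_a)$. For the node $u$ of $B$ above $w_{a+1},\dots,w_b$, define
\begin{equation}\label{eq.masked}
h_u=r_a^{-1}g_ur_b=(y_ar_a)^{-1}(y_br_b).
\end{equation}
These values again form a tree of products. The start signal is broadcast down the whole tree, and each piece $B$ runs the following routines.
\begin{enumerate}
\item[(R1)] When the start signal arrives, prepare the masks and give each node of $B$ copies of its two values $r_a,r_b$. Replace $g_u$ by $h_u$ at every node other than the root and the leaves of $B$. For each leaf $w$, write $h_w$ in a new register. Send all these masked registers to the helper.
\item[(R2)] When (R1) has ended and the root of $B$ is \emph{free}, replace its value by the masked value, send it to the helper, and start the helper.
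\item[(R3)] When the helper releases a leaf $w$, bring that register to grade $L$. Multiply it by $h_w^{-1}$, computed from $g_w,r_a,r_b$, and abandon it. There is one such routine for each leaf.
\item[(R4)] When all the routines (R3) have ended, uncompute the values $r_a$ and their copies, and test every mask. If all the tests pass, $B$ is \emph{finished}.
\item[(R5)] Otherwise, \emph{repair} $B$ at grade $L$. Compute all the $y_a$ from the leaves of the child pieces of $B$, or from its own leaves if $B$ is in the last generation. Apply $\rho_a\mapsto y_a\rho_a$ and uncompute the $y_a$. Then $B$ is finished.
\end{enumerate}
The root of the whole tree is free from the start. The root of any other piece is free when the parent piece has run (R3) for it and the grandparent piece, if there is one, is finished. A leaf of the whole tree is released when its piece and the parent of that piece are finished. These rules keep intact the values that a repair reads. They also imply that every piece above a leaf is finished before that leaf is released.

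\begin{theorem}\label{thm.eraser}
Let $p\le p_0$. There is a constant $\kappa$ such that, for every admissible $(M,L)$, the eraser has the following properties.
\begin{enumerate}
\item Its physical width is at most $4^M$, and $T_i\le M^{3/2}$ for every leaf $i$, whatever the input and the faults.
\item Suppose that it starts at time $t$ on a superposition of states $|\tree(g)\rangle$, possibly entangled with other systems, and that it has no failure of grade $L$ during $[t,t+M^{3/2}]$. Then, for all other systems including the environment, the run is equivalent to the following \emph{ideal run}. The map $|\tree(g)\rangle\mapsto|g\rangle$ is applied at time $t$, and the eraser is run on $|\tree(1,\dots,1)\rangle$. Whenever it releases a leaf, the corresponding true leaf is handed out.
\item For every $t$ and $i$, there is a function $Y_{t,i}$ of the faults in the eraser such that $\|2^{Y_{t,i}}\|\le2^{\kappa M}$, and $T_i\le Y_{t,i}$ under the hypothesis of item 2.
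\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $M$, with a constant $\kappa_M$ in item 3. For $M=M_0$, the running time is $O(ML^3)\le M^{3/2}$. All the claims then hold with $Y_{t,i}=M_0^{3/2}$ and $\kappa_{M_0}=\sqrt{M_0}$. Now let $M>M_0$, and recall that $L\le m^{1/10}$.

\emph{Item 1.} There are at most $2^M$ pieces. Each has width $2^{O(m)}$, including its helper, so the total is at most $4^M$. By Lemma~\ref{lem.program}, (R2) and (R3) take time $O(L^3)\le\sqrt m$, while (R1) and (R4) take time $O(m+L^4)=O(m)$. The products in (R5) are computed by balanced trees, so a repair takes time $O(mL^3)\le m^{3/2}$.

Fix a leaf $i$, and let $B_0,\dots,B_{m-1}$ be the pieces on the path from the root to $i$. Suppose that the helper of $B_j$ starts at time $t+s_j$. Let $x_j$ be the time it takes to release the leaf on the path. Let $z_j$ be the time it takes to release all its leaves, plus the duration of the repair of $B_j$ if there is one. Signals cross one generation in time $O(m)$. Hence, for an absolute constant $c$,
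\begin{equation}\label{eq.times}
\begin{aligned}
s_j&\le\max\big\{c(j+1)m,\ \ s_{j-1}+x_{j-1}+2\sqrt m,\ \ s_{j-2}+z_{j-2}+cm\big\},\\
T_i&\le s_{m-1}+3m^{3/2},
\end{aligned}
\end{equation}
where terms with negative indices are omitted. The second line uses the inductive bounds $x_j\le m^{3/2}$ and $z_j\le2m^{3/2}$. These bounds also give $T_i=O(m^{5/2})\le M^{3/2}$.

\emph{Item 2.} We assume nothing about the helpers here. Fix the faults and a sequence of outcomes. Routines of grade $L$ that overlap in time commute, so we may consider them one at a time. We claim that the unnormalized state of the real run is always obtained from that of the ideal run by the following map $V$:
\begin{itemize}
\item write $g_u$ in place of $1$ at every node that has not yet been masked in place;
\item in every unfinished piece that has run (R1), multiply $\rho_a$ and all copies of $r_a$ on the left by $y_a^{-1}$.
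\end{itemize}
This map acts only on registers of grade $L$, and it is controlled only by leaves that have not been released. It therefore commutes with everything done by the helpers, the environment and the outside systems.

It remains to follow the five routines. Newly prepared masks satisfy the claim, because $|\Omega\rangle$ is invariant. Computing or uncomputing $r_a$ preserves it, because $\pi(y\rho)=y\pi(\rho)$. By~\eqref{eq.masked}, the map $V$ does not change any $h_u$. So the registers sent in (R1) and (R2), and the multiplications in (R3), are the same in both runs. The tests commute with $V$. If they all pass, the masks are in the invariant state $|\mathbf{+}\rangle$, and $V$ acts trivially on them. Otherwise, (R5) undoes the action of $V$ on them. This proves the claim, and item 2 follows.

\emph{Item 3.} Call a piece $B$ \emph{spoiled} if a failure of grade $L'$ occurs in its routines or its helper during $[t,t+m^3]$. Since $2^{L'}=m^2$, this event has weight at most $2^{O(m)-m^2}$.

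Assume the hypothesis of item 2, and let $B$ be unspoiled. Its helper receives the tree of products~\eqref{eq.masked} and satisfies the hypothesis of item 2. By induction, it erases the masked inner nodes and returns the masked leaves unchanged. Then (R3) resets these leaves to $1$, and the masks are again in the state $|\Omega\rangle$ when they are tested. No coin of grade $L$ shows the unwanted outcome, so $B$ needs no repair.

For a leaf $w$ of $B$, let $Y^B_{t',w}$ be the functions given by item 3 for its helper, and define
\[
\Xi_{B,w}=\sum_{t'=t}^{t+m^3}2^{Y^B_{t',w}}+2^{2m^{3/2}}\,\mathbf 1[B\text{ is spoiled}].
\]
This depends only on the faults in $B$ and its helper, and
\[
\|\Xi_{B,w}\|\le(m^3+1)2^{\kappa_mm}+1\le2^{\kappa_mm+\sqrt m}.
\]
Whether or not $B_j$ is spoiled, we have $2^{x_j}\le\Xi_{B_j,w}$ for the leaf $w$ on the path, and $2^{z_j}\le\sum_w\Xi_{B_j,w}$.

Exponentiate~\eqref{eq.times}, replace maxima by sums, and insert these bounds. The resulting upper bound on $2^{T_i}$ is a function of the faults, and we call it $2^{Y_{t,i}}$. It equals $2^{3m^{3/2}}$ times a sum over at most $2^m$ sequences of indices, each going from some $j_0$ to $m-1$ by steps of length one or two. We may assume that $\kappa_m\geq\sqrt{M_0}\geq c+1$. The factors of a term then have weight at most
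\[
\begin{array}{ll}
2^{c(j_0+1)m}\le2^{\kappa_m(j_0+1)m}&\text{for the start,}\\[2pt]
2^{\kappa_mm+3\sqrt m}&\text{for a step of length one,}\\[2pt]
2^{(\kappa_m+1+c)m+\sqrt m}\le2^{2\kappa_mm+\sqrt m}&\text{for a step of length two.}
\end{array}
\]
Different steps involve different pieces, so the weights multiply. Therefore
\[
\|2^{Y_{t,i}}\|\le2^{3m^{3/2}}\,2^m\,2^{\kappa_mm^2+3m^{3/2}}\le2^{(\kappa_m+7M^{-1/4})M}.
\]
We take $\kappa_M=\kappa_m+7M^{-1/4}$. The sum of $M^{-1/4}$ over $M=2^{2^j}$ converges, so the constants $\kappa_M$ are bounded.
\end{proof}

\begin{remark}
It is essential that a piece starts before its parent has been tested. Collecting the result of a test takes time of order $m$. Waiting for it in every generation would add a constant to $\kappa_M$ at each level of the recursion. In~\eqref{eq.times}, this cost appears only in steps that skip a generation, and the skipped generation pays for it.
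\end{remark}

\section{Universal computation with constant time overhead}\label{sec:universal}

We use Barrington's theorem~\cite{Barrington} in the following form. There is a constant $c_1$ such that, for every formula $F$ of depth at most $M/c_1$, there are functions $g_1,\dots,g_{2^M}$ with values in $A_5$, each depending on one input bit, whose product is $1$ if and only if $F=0$.

\begin{proposition}\label{prop.gate}
Let $(M,L)$ be admissible, and let $F$ have depth at most $M/c_1$. The gate $(-1)^F$ is implemented by a routine, followed by an $(M,L)$-eraser, followed by a second routine. Both routines have grade $L$, size $2^{O(M)}$ and duration $O(M)$. The implementation is exact if there is no failure of grade $L$.
\end{proposition}

\begin{proof}
Whenever a register is needed in many places, we copy it as in Example~\ref{ex.fanout} and undo the copies afterwards. First compute the elements $g_i$, and let $y_i=g_1\cdots g_i$.

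Prepare $r_1,\dots,r_{2^M}$ in the uniform superposition over $G$. For this, prepare a mask, measure which of its words are junk, and keep the first word that is not. Set $r_0=1$ and measure all the products $h_i=r_{i-1}^{-1}g_ir_i$. For every $g$, the map $r\mapsto h$ is a bijection. Thus each outcome has an amplitude independent of $g$, and it leaves $r_i=y_i^{-1}h_1\cdots h_i$. Compute the products $h_1\cdots h_i$ classically, in depth $O(M)$, and use them to turn $r_i$ into $y_i$.

Write $y_a^{-1}y_b$ at each inner node $(a,b]$. Each $y_i$ is a product of at most $M$ node values, so all the $y_i$ can be cleared in $O(\log M)$ layers. We now have $|\tree(g)\rangle$. Apply the phase $-1$ if the root is not $1$. So far we have used $O(L)$ quantum layers and classical depth $O(M)$, so the time is $O(M+L^4)=O(M)$.

Run the eraser. When all the leaves have been released, the second routine uncomputes the $g_i$. Exactness follows from item 2 of Theorem~\ref{thm.eraser}.
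\end{proof}

Next, we pass from arbitrary gates to $H$ and $CCZ$ while losing only a constant factor in depth. The angle-doubling method is due to~\cite{CDKL}, and it was used for gate synthesis in~\cite{Jones}.

\begin{lemma}\label{lem.compile}
Let $U$ be a circuit of depth at most $\ell$ on $W\le2^\ell$ qubits, with arbitrary one- and two-qubit gates. There is a circuit on $W\ell^{O(1)}$ qubits that implements $U$ to within $2^{-2\ell}$ in diamond norm, with ancillas that start in $|0\rangle$ and are discarded. It consists of $O(1)$ layers of one-qubit Clifford$+T$ gates, followed by $O(\ell)$ layers of $H$ and $CCZ$ gates.
\end{lemma}

\begin{proof}
Write each gate as a product of $O(1)$ gates $\mathrm{CNOT}$, $H$ and $R(\theta)=\mathrm{diag}(1,e^{\mathrm i\theta})$. Supply each $R(\theta)$ with ancillas $R(2^j\theta)|+\rangle$, $0\le j<K$. A CNOT from the data to ancilla $j$, followed by a measurement of that ancilla, applies $R(\pm2^j\theta)$ up to a phase, with a uniformly random sign. Try $j=0,1,\dots$ until the first plus sign. The total rotation is then $R(\theta)$.

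Let the data qubit move along the line of ancillas and back, and start each gate when its inputs arrive, as in Lemma~\ref{lem.program} but with ideal operations of unit duration. A gate that needs $J$ attempts takes time $O(J)$. With an unlimited supply of ancillas, the numbers $J$ are independent and $\mathbb E(3/2)^J=3$. The circuit has $W2^{O(\ell)}$ paths, each with $O(\ell)$ gates. So the probability that some path needs more than $K$ attempts is at most $2^{O(\ell)}(2/3)^K$. This is at most $2^{-4\ell}$ for some $K=O(\ell)$, and we stop the procedure after time $O(\ell)$.

By~\cite{KMM}, a one-qubit gate is approximated to within $\delta$ by $O(\log(1/\delta))$ Clifford$+T$ gates using $O(1)$ ancillas. Hence all our ancillas can be prepared in parallel, in depth $O(\ell)$, with total error at most $2^{-4\ell}$. Now make the measurements and the classical control coherent. This needs only Toffoli gates and controlled Clifford gates, so the result is a Clifford$+T$ circuit of depth $O(\ell)$ on $W\ell^{O(1)}$ qubits.

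Finally, $H$, $CCZ$ and ancillas $|1\rangle$ give $X$, CNOT and Toffoli. We apply $T$ to a qubit by adding its value, modulo $8$, to a register in the state $8^{-1/2}\sum_{k=0}^7e^{-\mathrm i\pi k/4}|k\rangle$. This leaves the register unchanged, and the state is a product of three states $T^{-2^j}|+\rangle$. We give each wire one such register.
\end{proof}

\begin{theorem}\label{thm.main}
There are constants $p_0>0$ and $C$ with the following property. Consider a circuit of depth $D$ on $W$ qubits, with arbitrary one- and two-qubit gates, whose input and final measurement are in the computational basis. Let $0<\varepsilon\le1/4$ and $\ell=\lceil\log(WD/\varepsilon)\rceil$. Then there is a physical circuit of
\[
\text{depth at most } C(D+\ell)\quad\text{and}\quad\text{width at most } CW2^{(\log\ell)^C}
\]
whose output, under any local stochastic noise of rate $p\le p_0$, is within total variation distance $\varepsilon$ of the ideal output. The depth and the width include all classical processing.
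\end{theorem}

\begin{proof}
By decreasing $\varepsilon$, we may assume that $\ell$ exceeds any given constant. Let $L=\lceil\log\ell\rceil+3$, and let $M$ be the least number of the form $2^{2^j}$ with $M\geq L^{20}$. Then $M\le L^{40}$, the pair $(M,L)$ is admissible, $M=o(\ell)$ and $\ell^2\le2^M$. We keep the data at grade $L$ and cut the circuit into $\lceil D/\ell\rceil$ segments of depth at most $\ell$.

Apply Lemma~\ref{lem.compile} to a segment, and cut the result into circuits of depth $\mu=\Theta(M)$. We choose the constant so that Theorem~\ref{thm.formulas} gives formulas of depth at most $M/c_1$. The segment becomes a sequence of $O(\ell/M)$ stages. In a stage of formula gates, copy each qubit once for each formula that contains it, apply Proposition~\ref{prop.gate} to the copies, and undo the copies. Call each formula gate, each copying or undoing, and each one-qubit gate a \emph{task}. A task starts as soon as the tasks that supply its qubits have ended. This defines a program of physical width $W2^{O(M)}$.

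Each task has $2^{O(M)}$ immediate predecessors and successors. Its signals therefore take time $O(M)$, which we include in its duration. A chain of successive tasks has length $O(\ell/M)$, so there are at most $W2^{O(\ell)}=2^{O(\ell)}$ chains. The running time $\Delta$ of the program is at most the largest total duration of a chain. By item 1 of Theorem~\ref{thm.eraser}, we always have $\Delta\le\ell^2$.

To each task, assign a function $\Xi$ of its own faults. For a formula gate, take
\[
\Xi=2^{O(M)}\sum_t\sum_i2^{Y_{t,i}},
\]
where $t$ runs over the $\ell^2$ possible starting times of its eraser and $i$ over the $2^M$ leaves. For any other task, take $\Xi=2^{O(M)}$. By item 3 of Theorem~\ref{thm.eraser}, we have $\|\Xi\|\le2^{O(M)}$. If there is no failure of grade $L$, each task lasts at most $\log\Xi$ steps, and so
\[
2^\Delta\le\sum_{\text{chains}}\ \prod_{\text{tasks in the chain}}\Xi.
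\]
Different tasks have disjoint locations, so the right-hand side has weight at most $2^{c_2\ell}$ for a constant $c_2$. By Markov's inequality, it exceeds $2^{(c_2+2)\ell}$ with probability at most $2^{-2\ell}$. We allot $(c_2+2)\ell$ steps to the segment. For the estimate above, we imagine that the program continues without faults after that time.

The segment has at most $W2^{O(M)}=2^{\ell+o(\ell)}$ possible failures of grade $L$, each of weight at most $2^{O(L^2)-8\ell}$. Their total probability is at most $2^{-2\ell}$. Thus, except with probability $2\cdot2^{-2\ell}$, the program ends on time and implements the circuit of Lemma~\ref{lem.compile} exactly.

Run the segments one after another, reusing the qubits and bits. Starting the preparation of resources, loading the input and measuring the output each take $O(L^3)=O(\ell)$ steps. The total depth is $O(\ell\lceil D/\ell\rceil)=O(D+\ell)$, and the width is $W2^{O(L^{40})}$. Including the error from Lemma~\ref{lem.compile}, the total error is at most $3D\,2^{-2\ell}\le\varepsilon$.
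\end{proof}

For decision problems, the dependence of the depth on the width disappears.

\begin{corollary}
If only one output bit is read, the depth in Theorem~\ref{thm.main} can be taken to be $O(D+\log(1/\varepsilon))$. In particular, every problem decided with bounded error by quantum circuits of logarithmic depth is decided by noisy physical circuits of logarithmic depth and polynomial width.
\end{corollary}

\begin{proof}
Keep only the gates in the past of the output qubit. They act on at most $2^D$ qubits, so $\ell=O(D+\log(1/\varepsilon))$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that universal fault-tolerant computation can proceed at the pace of transversal gates, up to a constant factor and an additive logarithm, even when decoding takes time. The slow logical measurements are made rare, and the work between them is done on masked data by weakly protected qubits. The constants in the proof are very large, and the scheme is not meant for practical use.

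Several questions remain. The first is whether the classical gates can also be noisy, as in the model of~\cite{AB}. Our schedule lets unreliable events steer well-protected gates after a short delay, and we do not know how to do this with noisy control. The second is whether the space overhead can be made polylogarithmic, as in~\cite{TY}; constant overhead in space and time together is impossible in general~\cite{BHT}. Finally, one may ask how far the additive term $\log(WD/\varepsilon)$ can be reduced.

\end{document}
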